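\documentclass[12pt]{article}

\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}

\title{Zoll Metrics with Two Polynomial Integrals:\\The Degrees That Force Rotational Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\vspace{-3em}

\begin{abstract}
We determine all pairs $n_1\le n_2$ for which two independent first integrals, polynomial in the momenta of degrees $n_1$ and $n_2$, force a Zoll metric on the $2$-sphere to be rotationally symmetric. This happens exactly when $n_1\le2$ or $n_1=n_2\le4$. Consequently, the symmetry assumption can be removed from the classification of Dullin, Matveev, Palshin, and Scapucci: up to scale, their family contains every non-round Zoll metric with two independent integrals of degree at most three. The bound three is sharp, since we construct Zoll metrics with a cubic and a quartic integral and no Killing vector field.
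\end{abstract}

\section{Introduction}\label{sec1}

A smooth Riemannian metric on $\mathbb{S}^2$ is a {\it Zoll metric} if each of its geodesics is closed. The examples of Zoll~\cite{Zoll} and the normal form of Funk~\cite{Funk} are rotationally symmetric, but Guillemin~\cite{Guillemin} showed that the round metric has many Zoll deformations without symmetry; see also~\cite{Besse}. LeBrun and Mason~\cite{LM02,LM10} described arbitrary Zoll metrics by totally real surfaces in $\C P^2$.

The geodesic flow of a Zoll metric always has three independent smooth integrals, and one can ask when they may be chosen polynomial in the momenta. Linear and quadratic integrals on the sphere were classified by Kolokoltsov~\cite{Kolokoltsov}. Kiyohara~\cite{Kiyohara91} proved that two quadratic integrals, independent modulo the energy, force constant curvature. He also constructed Zoll metrics with one integral of high degree~\cite{Kiyohara01}, and Matveev~\cite{Matveev} showed that these have no further polynomial integral.

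Metrics with a linear and a cubic integral were studied by Matveev and Shevchishin~\cite{MS} and by Valent, Duval, and Shevchishin~\cite{VDS}. Novichkov~\cite{Novichkov} and Valent~\cite{Valent} considered a linear integral together with one of higher degree. Recently, Dullin, Matveev, Palshin, and Scapucci~\cite{DMPS} listed all rotationally symmetric Zoll metrics with a cubic integral. In these works the linear integral is assumed from the start, and it reduces the problem to functions of one variable.

In this paper we assume no symmetry, and we find all degrees in which symmetry is a consequence of superintegrability. The correspondence of LeBrun and Mason turns polynomial integrals into polynomials on a complex quadric, which we then study at infinity.

\subsection{The Rotationally Symmetric Cubic Family}\label{sec11}

Up to isometry and scale, a rotationally symmetric Zoll metric has Funk's form
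\begin{equation}\label{funk}
g=\frac{(1+h(x))^2}{1-x^2}\,dx^2+(1-x^2)\,dy^2
\end{equation}
with $h$ odd, see~\cite[Corollary~4.16]{Besse}. By~\cite[Theorem~1]{DMPS}, the metrics~\eqref{funk} that have a cubic integral functionally independent of the integrals of lower degree are, up to isometry, those with
\begin{equation}\label{family}
\begin{gathered}
h(x)=x\sqrt{\frac{Q_1(x)-2\sqrt{Q_2(x)}}{Q_2(x)}},\qquad
Q_1(x)=-(2\sigma_1+1)x^2+2\sigma_1+3,\\
Q_2(x)=(2\sigma_1+4\sigma_2+1)x^4-(6\sigma_1+8\sigma_2+3)x^2+4\sigma_1+4\sigma_2+3,\\
\sigma_1>-\frac32,\qquad -\sigma_1-\frac34<\sigma_2<\frac{(2\sigma_1+1)(2\sigma_1-3)}{16}.
\end{gathered}
\end{equation}

\subsection{Pairs of Polynomial Integrals}\label{sec12}

Let $H$ be the Hamiltonian of the geodesic flow. An {\it integral of degree $n\ge1$} is a smooth real first integral on $T^*\mathbb{S}^2$ that is a homogeneous polynomial of degree $n$ in the momenta. Two integrals $F_1,F_2$ are {\it independent} if $dH\wedge dF_1\wedge dF_2\not\equiv0$. Integrals of degree one correspond to Killing vector fields. Since the isometry group is compact, a non-zero linear integral exists if and only if the metric is rotationally symmetric.

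\subsection{Main Result}\label{sec13}

\begin{theorem}\label{t1}
Let $1\le n_1\le n_2$.
\begin{enumerate}[label=(\roman*)]
\item If $n_1\le2$ or $n_1=n_2\le4$, then every Zoll metric on $\mathbb{S}^2$ with independent integrals of degrees $n_1$ and $n_2$ is rotationally symmetric.
\item For every other pair, in particular for $(n_1,n_2)=(3,4)$, there is a Zoll metric on $\mathbb{S}^2$ with independent integrals of degrees $n_1$ and $n_2$ and with no non-zero Killing vector field.
\end{enumerate}
\end{theorem}
\begin{proof}
Part~(i) is proved in Sections~\ref{sec21}--\ref{sec26} and part~(ii) in Section~\ref{sec27}.
\end{proof}

The classification of~\cite{DMPS} therefore holds without its symmetry hypothesis.

\begin{theorem}\label{t2}
A Zoll metric on $\mathbb{S}^2$ has two independent integrals of degree at most $3$ if and only if, up to isometry and scale, it is round or is given by~\eqref{funk} and~\eqref{family}.
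\end{theorem}
\begin{proof}
By Theorem~\ref{t1}, such a metric can be written as~\eqref{funk}. If it is not round, its integrals of degree at most $2$ are polynomials in $H$ and $p_y$, see~\cite{Kiyohara91} and~\cite[Section~2.1]{DMPS}. One of the two given integrals is not a function of $H$ and $p_y$, so the result quoted in Section~\ref{sec11} applies. The same result gives the converse.
\end{proof}

\section{Proof of Theorem~\ref{t1}}\label{sec2}

We realise the integrals as the real elements of an algebra $A$ of polynomials on a quadric. Complex conjugation in $A$ need not preserve the degree of a polynomial, so we first find a weighted degree that it does preserve. The leading terms for this degree live on a sphere with at most three cone points. In each of the resulting cases we obtain a linear integral.

\subsection{Integrals as Polynomials on a Quadric}\label{sec21}

Consider the affine quadric with its holomorphic symplectic form
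$$
X=\{(u,v,L)\in\C^3: uv+L^2=1\},\qquad
\Omega=\frac{dL\wedge dv}{v}=-\frac{dL\wedge du}{u},
$$
and define a bracket by $dF\wedge dG=\{F,G\}\,\Omega$. Here $L$ is only a coordinate. Let $\overline X=X\cup\Delta$ be the projective closure, where $\Delta$ is the conic at infinity. Put $\iota=-\mathrm{id}$ and $N_0=\{L\in\R,\ v=\bar u\}\subset X$.

Let $\mathbb D$ be the closed unit disc bundle of a metric on $\mathbb{S}^2$. In an oriented orthonormal frame, a point $\lambda$ of a fibre represents the complex direction $(1+\lambda^2)e_1+i(1-\lambda^2)e_2$. The interior of $\mathbb D$ is a complex surface. Its holomorphic functions are those that are holomorphic in $\lambda$ and are annihilated by the geodesic vector field, continued analytically in $\lambda$. We use the following results of LeBrun and Mason~\cite{LM02,LM10}.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} For each Zoll metric there is a continuous map $\Psi\colon\mathbb D\to\overline X$ with $\Psi(-\lambda)=\iota\Psi(\lambda)$. On $\partial\mathbb D$ it is the projection to the space of oriented geodesics, which is thereby embedded as a smooth totally real sphere $N\subset X$. It maps the interior of $\mathbb D$ biholomorphically onto $\overline X\setminus N$, and the zero section onto $\Delta$.
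\item\label{T2} The restriction of $\Omega$ to $N$ is purely imaginary.
\item\label{T3} Conversely, every smooth $\iota$-invariant sphere that is sufficiently $C^\infty$-close to $N_0$ and satisfies~\ref{T2} arises in this way from a smooth Zoll metric.
\end{enumerate}
In~\cite{LM02,LM10} these are stated for $\C P^2=\overline X/\iota$. The form above follows by passing to the double covers branched along the conic and the zero section.

A polynomial on $X$ is determined by its restriction to $N$. We call it {\it real} if this restriction is real-valued.

\begin{prop}\label{p1}
The integrals of degree $n$, restricted to unit covectors, are exactly the real polynomials on $X$ of degree at most $n$ and of parity $(-1)^n$ under~$\iota$.
\end{prop}
\begin{proof}
An integral of degree $n$ is the same as a smooth real function on $N$ whose Fourier series on each fibre of $\partial\mathbb D$ contains only $\lambda^{-n},\lambda^{-n+2},\dots,\lambda^n$. By~\ref{T1}, its continuation in $\lambda$ is a continuous function on $X$, holomorphic off $N$, with a pole of order at most $n$ along $\Delta$. A totally real surface is a removable singularity, so this function is a polynomial of degree at most $n$. Conversely, such a polynomial has a pole of order at most $n$ at the centre of each disc. Its Fourier series thus has no terms below $\lambda^{-n}$ and, if it is real, none above $\lambda^n$.
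\end{proof}

Let $A\subset\C[X]$ be the complex span of the real polynomials. Conjugation on $N$ defines an antilinear involution $\sigma$ of the algebra $A$, which commutes with $\iota$. By~\ref{T2}, $A$ is closed under the bracket and
$$
\sigma\{F,G\}=-\{\sigma F,\sigma G\}.
$$
Two integrals are independent if and only if their polynomials have non-zero bracket.

\subsection{Weights and Positivity}\label{sec22}

Substituting $u=(1-L^2)/v$, we write each polynomial on $X$ as a linear combination of monomials $L^jv^k$ with $j\ge0$ and $k\in\mathbb Z$. We call $k$ the {\it weight} of the monomial. The polynomials without positive weights form the ring $\C[u,L]$. For $s\in\mathbb Q$ put
$$
\deg_s(L^jv^k)=j+k+sk .
$$
Let $\deg_sF$ be the largest of these numbers over the monomials of $F$, and let $F^{(s)}$ be the sum of the terms where it is attained. Thus $\deg_0=\deg$ is the usual degree. The function $s\mapsto\deg_sF$ is convex and piecewise linear, and its one-sided slopes are the lowest and highest weights of $F^{(s)}$. For monomials of weights $k,k'$ and $\deg_s$-degrees $D,D'$ we have
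\begin{equation}\label{bracket}
\{M,M'\}=(Dk'-D'k)\,MM'/L .
\end{equation}
If $b$ is the denominator of $s$, then $F^{(s)}$ is a monomial times a polynomial in $\eta=v^b/L^{b(1+s)}$. By the {\it roots} of $F^{(s)}$ we mean the non-zero roots of this polynomial.

If $\deg F=n$, then $F^{(0)}$ defines a binary form of degree $2n$ on $\Delta\cong\C P^1$, the {\it leading form} of $F$. It is the holomorphic tensor used by Kolokoltsov~\cite{Kolokoltsov}. We call $F$ {\it stable} if $n\ge1$ and all zeros of its leading form have multiplicity less than $n$. The multiplicity at the point $p\in\Delta$ with $[u:v:L]=[0:1:0]$ equals $n$ minus the highest weight of $F^{(0)}$.

Using $SO(3,\C)$, we may choose coordinates so that $p$ and $p^*=[1:0:0]$ are any two distinct points of $\Delta$. The ring $\C[u,L]$ depends only on $p$. Moving $p^*$ replaces $L$ by $L+cu$, which changes neither $\deg_s$ nor $F^{(s)}$ for $s>0$. The change $(u,v,L)\mapsto(v,u,-L)$ reverses the signs of the weights and of $s$.

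The form $\Omega$ does not vanish on the totally real surface $N$, so it defines a probability measure on $N$ with full support. Let $\tau(F)$ be the mean of $F\in\C[X]$. The form $F\Omega$ is closed and $N_0$ generates $H_2(X,\mathbb Z)$. Hence the mean can be computed on $N_0$:
\begin{equation}\label{mean}
\tau(F)=\frac12\int_{-1}^1F_0(L)\,dL,
\qquad F_0=\text{the part of $F$ of weight zero}.
\end{equation}

\begin{prop}\label{p2}
The weights of a non-zero real polynomial are neither all negative nor all positive. Two real polynomials in $\C[u,L]$ have zero bracket.
\end{prop}
\begin{proof}
The first claim follows from~\eqref{mean} and $\tau(F^2)>0$. For the second, the real polynomial $i\{F,G\}$ has only negative weights.
\end{proof}

\begin{prop}\label{p3}
Let $Q\in\C[u,L]$ be real, even, non-constant, and of degree at most $4$, with $Q_0=c_0+cL^2$. Then $c_0,c\in\R$ and $c\neq0$. For a suitable choice of $p^*$,
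\begin{equation}\label{Qform}
(Q-c_0)/c=L^2(1+c_1u^2+c_2uL),\qquad c_1,c_2\in\C .
\end{equation}
If $c_1=c_2=0$, in particular if $\deg Q=2$, then $L$ is real.
\end{prop}
\begin{proof}
By~\eqref{mean}, $Q$ has mean $c_0+c/3$ and variance $4c^2/45$, which gives the first claim. We may now assume $Q_0=L^2$. Then $\tau(Q^k)=1/(2k+1)$ for all $k$. A compactly supported measure on $\R$ is determined by its moments, so $Q\ge0$ on $N$.

Consider the disc of~\ref{T1} centred at $p$. On it $v$ has a simple pole at the centre, where $u/v$ and $L/v$ vanish. So $u$ and $L$ are holomorphic on the disc and, being odd in $\lambda$, vanish at the centre. Therefore $Q$ is holomorphic on the disc, real on its boundary, and zero at its centre. Thus $Q$ vanishes on the disc. The boundary circle consists of minima of $Q|_N$, and $N$ is totally real, so $dQ=0$ at all points of this circle.

The function $u$ is not identically zero on the disc, since $uv=1-L^2$, and $(u,L)$ are coordinates on $X$ where $u\neq0$. Let $\beta(u,L)=0$ be the irreducible plane curve containing the image of the disc. Then $Q$ vanishes on this curve and $dQ$ vanishes at infinitely many of its points, so $\beta^2$ divides $Q$. From $\beta(0,0)=0$ and $Q(0,L)=L^2$ we get $\beta(0,L)=L$, up to a factor. The curve is $\iota$-invariant, so $\beta$ is odd. As $\deg\beta\le2$, we have $\beta=L+c'u$. Taking $\beta$ as the new coordinate $L$ gives~\eqref{Qform}. Finally, $L^2\ge0$ on $N$ implies that $L$ is real.
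\end{proof}

We now begin the proof of Theorem~\ref{t1}(i). Let $P_1,P_2$ be the polynomials of the two integrals, so that $\{P_1,P_2\}\neq0$. Until the end of Section~\ref{sec26} we suppose, for a contradiction, that
\begin{equation}\label{nolinear}
\text{there is no real polynomial of degree one.}
\end{equation}
After renumbering, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item\label{ca} $P_1$ is even and $\deg P_1=2$;
\item\label{cb} $P_1,P_2$ are odd and of degree $3$;
\item\label{cc} $P_1,P_2$ are even and of degree $4$.
\end{enumerate}
In case~\ref{ca}, $P_1$ is stable. Otherwise we could place a multiple zero of its leading form at $p$, so that $P_1\in\C[u,L]$, and Proposition~\ref{p3} would contradict~\eqref{nolinear}.

\subsection{A Degree Preserved by Conjugation}\label{sec23}

Let $K$ be the fraction field of $A$. The extension $\C(X)/K$ is finite. The form $\Omega=dP_1\wedge dP_2/\{P_1,P_2\}$ is defined over $K$, and $\sigma\Omega=-\Omega$.

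Let $E$ be an irreducible curve on a smooth projective model of $K$ along which $\Omega$ has a pole of order $m+1\ge2$. It defines a degree function $d_E=-\ord_E/m$ on $K$. Denote the set of these functions by $\mathcal V(K)$, and define $\mathcal V(\C(X))$ in the same way. If a curve $E$ of a model of $\C(X)$ lies over a curve $E'$ of a model of $K$ with ramification index $e$, then
\begin{equation}\label{ram}
\ord_E\Omega+1=e\,(\ord_{E'}\Omega+1).
\end{equation}
So restriction maps $\mathcal V(\C(X))$ onto $\mathcal V(K)$. The involution $\sigma$ acts on $\mathcal V(K)$.

\begin{prop}\label{p4}
Each $\deg_s$ belongs to $\mathcal V(\C(X))$. For every other $d\in\mathcal V(\C(X))$ there is $s\in\mathbb Q$ with the following property. If $F\in\C[X]$, $D=\deg_sF>0$, and all roots of $F^{(s)}$ have multiplicity less than $D$, then $d(F)>D$.
\end{prop}
\begin{proof}
Given $s$, choose a Laurent monomial $x$ in $L,v$ with $\deg_sx=-1/b$. Then $(x,\eta)\in\C\times\C^*$ are birational coordinates in which $\Omega/L=\pm\,dx\wedge d\eta/(x\eta)$. Along $x=0$ the form $\Omega$ has a pole of order $b+1$, and the corresponding degree is $\deg_s$.

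Now let $d=d_E$ and $\alpha=d(L)$. Then $\ord_E(\Omega/L)+1=m(\alpha-1)$. The form $\Omega/L=d\log L\wedge d\log v$ has at most simple poles on every model, so $\alpha\ge1$. Define $s$ by $d(v)=\alpha(1+s)$. Then $d=\alpha\deg_s$ on monomials, so the centre of $E$ on $\C\times\C^*$ lies in $\{x=0\}$. Since $d\neq\deg_s$, it is a point $(0,\eta_0)$. The number $m(\alpha-1)$ is the log discrepancy of $E$ for the boundary $\{x=0\}$, hence it is positive.

Write $F=x^{-bD}\widetilde F$, and let $\mu<D$ be the order of $\widetilde F(0,\eta)$ at $\eta_0$. If $\mu>0$, the boundary $\{x=0\}+\mu^{-1}\{\widetilde F=0\}$ is log canonical at $(0,\eta_0)$ by inversion of adjunction~\cite[Theorem~5.50]{KM}. So $\ord_E\widetilde F\le\mu m(\alpha-1)$, which also holds for $\mu=0$. Therefore $d(F)\ge\alpha D-\mu(\alpha-1)>D$.
\end{proof}

\begin{prop}\label{p5}
In suitable coordinates there is a rational $s_0\ge0$ such that $\delta=\deg_{s_0}|_K$ has the following properties:
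\begin{enumerate}[label=(\roman*)]
\item $\delta\circ\sigma=\delta$;
\item if $d\in\mathcal V(K)$ and $d\le\delta$ on $A$, then $d=\delta$.
\end{enumerate}
In case~\ref{ca} one can take $s_0=0$.
\end{prop}
\begin{proof}
It suffices to find non-zero real polynomials $P,G$ such that some $\deg_{s_0}$ is the only element of $\mathcal V(\C(X))$ minimising $(d(P),d(G))$ in the lexicographic order. Then $\delta$ is the only minimiser in $\mathcal V(K)$, and (i) and (ii) follow. If $s_0<0$, we exchange $p$ and $p^*$.

Let $P$ be non-constant. If $s>0$ and $P^{(0)}$ has a weight $\ge0$, then all weights of $P^{(s)}$ lie between $0$ and $\deg_sP/(1+s)$. So $P$ satisfies the hypothesis of Proposition~\ref{p4} at $s$. The same holds if $s<0$ and $P^{(0)}$ has a weight $\le0$.

Suppose that some real $P$ is stable. Then $P^{(0)}$ has weights of both signs, the hypothesis of Proposition~\ref{p4} holds for all $s$, and $\deg_sP>\deg P$ for $s\neq0$. So $\deg_0$ is the only minimiser of $d(P)$, and we take $G=1$. This covers case~\ref{ca}.

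Suppose that no real polynomial is stable. Then $P_1,P_2$ have the same degree $n\in\{3,4\}$. A generic member of a pencil of binary forms has simple zeros away from the base points. So the leading forms of $P_1,P_2$ have a common zero of multiplicity at least $n$, which we take as $p$. By Proposition~\ref{p2}, one of the two polynomials, call it $P$, has highest weight $a\ge1$. This weight occurs only in degree $n-2$. Let $-k\le0$ be the highest weight of $P^{(0)}$. If the leading form of $P$ has a second zero of multiplicity $n$, we take it as $p^*$.

The hypothesis of Proposition~\ref{p4} now holds for $s\le0$. For $s>0$,
$$
\deg_sP=\max(n-ks,\ n-2+as)>1,
$$
and $P^{(s)}$ has at most two terms, hence only simple roots. So the hypothesis holds for all $s$. The minimisers of $d(P)$ are therefore the $\deg_s$ with $s$ in the set $I$ where $\deg_sP$ is least. If $k>0$, then $I$ is a point and we are done. If $k=0$, then $I$ is a closed interval, bounded above, and $P^{(s)}$ is a multiple of $L^n$ in its interior.

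In the latter case take $G=i\{P_1,P_2\}$. We claim that $\deg_sG$ is not constant on any subinterval of $I$. Otherwise $G^{(s)}$ is a multiple of some $L^j$ at an interior point $s$. For large $r$, the function $P^{1/n}$ is single-valued on the torus $|L|=r$, $|v|=r^{1+s}$. On this torus the form
$$
P^{-(j+1)/n}G\,\Omega=iP^{-(j+1)/n}dP_1\wedge dP_2
$$
is exact. But as $r\to\infty$ its integral tends to a non-zero multiple of $\int d\log L\wedge d\log v\neq0$. This proves the claim.

If $I$ is unbounded, the slope of $\deg_sG$ for $s\ll0$ is the lowest weight of $G$. It is non-positive by Proposition~\ref{p2} and non-zero by the claim. So in all cases the convex piecewise linear function $\deg_sG$ has exactly one minimum point $s_0$ on $I$, and $s_0$ is rational.
\end{proof}

\subsection{The Curve at Infinity}\label{sec24}

Let $\Gamma$ be the smooth curve that defines $\delta$, and let $m+1$ be the order of the pole of $\Omega$ along it. If $F\in A$ and $\delta(F)=D$ is a positive integer, then $\Omega^{\otimes D}/F$ has a pole of order $D$ along $\Gamma$. The inverse of its Poincar\'e residue is a meromorphic section $[F]$ of $T\Gamma^{\otimes D}$, which we call the {\it symbol} of $F$. It depends linearly on $F$ and determines $F$ up to elements of smaller $\delta$-degree.

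\begin{prop}\label{p6}
The curve $\Gamma$ is $\C P^1$. There are integers $N_q\ge1$, $q\in\Gamma$, with $\sum_q(1-1/N_q)<2$, such that for each integer $D\ge1$ the symbols of degree $D$ are exactly the non-zero holomorphic sections $f$ of $T\Gamma^{\otimes D}$ satisfying
\begin{equation}\label{orders}
\ord_qf\ge D(1-1/N_q)\qquad\text{for all }q .
\end{equation}
In particular, there are at most three {\it cone points}, that is, points with $N_q>1$. If there are three, then $\delta$ takes only integer values.
\end{prop}
\begin{proof}
{\it Step 1: a model.} Call a valuation of $K$ {\it interior} if it is the restriction of the order along a curve in $X$, or the image of such a restriction under $\sigma$. An element $F\in K$ lies in $A$ if and only if $F$ and $\sigma F$ are polynomials, that is, if and only if all interior valuations of $F$ are non-negative. By~\eqref{ram}, $\Omega$ has order zero at each interior valuation.

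A dominant rational map of surfaces contracts only finitely many curves and misses only finitely many curves. So there is a smooth projective model $S$ of $K$ on which $\Gamma$ and all interior valuations appear as curves, and the non-interior curves of $S$ form a divisor $B\supset\Gamma$. We have $A=\mathcal O(S\setminus B)$, and the divisor of $\Omega$ is supported on $B$.

{\it Step 2: $B'=B-\Gamma$ is negative definite.} A real polynomial with $\delta\le0$ is a constant plus terms of negative weight. By~\eqref{mean} its variance is zero, so it is constant. Since $\delta\circ\sigma=\delta$, all elements of $A$ with $\delta\le0$ are constant. Thus $h^0(S,jZ)=1$ for all $j\ge0$ and all effective divisors $Z$ supported on $B'$.

Suppose that $B'$ is not negative definite. Then it supports an effective divisor $Z\neq0$ such that either $Z^2>0$, or $Z$ is orthogonal to all components of $B'$. The first option contradicts the Riemann--Roch theorem. For the second, note that the common polar divisor of $P_1,P_2$ is supported on $B$ and has positive square. The Hodge index theorem then gives $Z\cdot\Gamma>0$. Hence $Z^2=0$ and $K_S\cdot Z=-(m+1)\Gamma\cdot Z<0$, which again contradicts the Riemann--Roch theorem.

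By Grauert's criterion we can contract $B'$ and obtain a normal Moishezon surface $Y$. We keep the name $\Gamma$ for the image of $\Gamma$ and use Mumford's intersection theory. Then
$$
K_Y=-(m+1)\Gamma,\qquad \Gamma^2>0,\qquad
H^0(Y,j\Gamma)=\{F\in A:\delta(F)\le j/m\}.
$$

{\it Step 3: $(Y,\Gamma)$ is purely log terminal along $\Gamma$.} Let $E$ be an exceptional curve over a point of $\Gamma$, and let $c>0$ be its coefficient in the pull-back of $\Gamma$. Its log discrepancy is $\ord_E\Omega+1+mc$. Suppose this is not positive. Then $\Omega$ has a pole of order $m'+1$ along $E$, with $m'\ge mc>0$. If $F\in A$ has a pole of order $j$ along $\Gamma$, then $-\ord_EF\le jc$, so $d_E(F)\le jc/m'\le\delta(F)$. This contradicts Proposition~\ref{p5}(ii).

By the classification of such pairs, see~\cite[Section~4.1]{KM} and~\cite[Section~2.1]{Prokhorov}, near each $q\in\Gamma$ the pair $(Y,\Gamma)$ is the quotient of $(\C^2,\{x=0\})$ by a diagonal cyclic group acting freely off the origin. Let $N_q$ be the order of this group. The adjunction formula reads
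\begin{equation}\label{adj}
2-2\,\mathrm{genus}(\Gamma)-\sum_q(1-1/N_q)=m\Gamma^2>0 .
\end{equation}
So $\Gamma\cong\C P^1$ and the stated inequality holds.

{\it Step 4: symbols.} In a chart $(x,y)$ as above, $\Omega$ is a unit times $x^{-m-1}dx\wedge dy$. The local sections $F$ of $\mathcal O(Dm\Gamma)$ correspond to the invariant tensors
$$
F/\Omega^{\otimes D}=\psi(x,y)\,(x\partial_x\wedge\partial_y)^{\otimes D}
$$
with $\psi$ holomorphic, and the symbol is $\psi(0,y)\,\partial_y^{\otimes D}$. In the coordinate $y^{N_q}$ on $\Gamma$, these are exactly the sections satisfying~\eqref{orders}. So the sheaf of such sections is $\mathcal O(Dm\Gamma)/\mathcal O((Dm-1)\Gamma)$. Sakai's vanishing theorem~\cite[Theorem~5.1]{Sakai} states that $H^1(Y,K_Y+Z)=0$ for every nef divisor $Z$ with $Z^2>0$ on a normal Moishezon surface. Hence $H^1(Y,(Dm-1)\Gamma)=0$, and every global section lifts to $A$.

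Finally, suppose there are three cone points. Their orders are $(2,2,k)$, $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$. Let $\ell$ be the least common multiple of the orders. Then $\ell\,\Gamma^2$ is an integer, and~\eqref{adj} gives $m\ell\,\Gamma^2\in\{1,2\}$. At a point of order $2$, invariance of $\Omega$ under $(x,y)\mapsto(-x,-y)$ shows that $m$ is odd. So $m=1$.
\end{proof}

For $F\in A$ with $\delta(F)=D$ a positive integer, put $\theta_q(F)=D-\ord_q[F]$. These numbers can be read off on $X$. The inclusion $K\subset\C(X)$ induces a non-constant map $\rho$ from the $\eta$-sphere of $\deg_{s_0}$ to $\Gamma$. If $F^{(s_0)}=L^D\varphi(\eta)$, then $\rho^*[F]^{-1}$ is a constant multiple of $(d\eta/\eta)^{\otimes D}/\varphi(\eta)$. Therefore
\begin{equation}\label{theta}
\begin{aligned}
\text{highest weight of }F^{(s_0)}&=e_+\,\theta_{\rho(\infty)}(F),\\
\text{lowest weight of }F^{(s_0)}&=-e_-\,\theta_{\rho(0)}(F),
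\end{aligned}
\end{equation}
with positive integers $e_\pm$ that do not depend on $F$.

\begin{prop}\label{p7}
Suppose that there are three cone points.
\begin{enumerate}[label=(\roman*)]
\item There is no symbol of degree $1$, and any two symbols of degree $3$ are proportional.
\item If at most one cone point has order $2$, then there is no symbol of degree $2$, and any two symbols of degree $4$ are proportional.
\item Every non-constant $F\in A$ has $\theta_q(F)\ge0$ for all $q$. If $\theta_q(F)=0$, then $\delta(F)$ is even and $[F]$ is a power of a symbol $[Q]$ of degree $2$ with $\theta_q(Q)=0$.
\item If $\delta(Q)=2$ and $\delta(R)=3$, then $\theta_q(R)\ge\theta_q(Q)$ for all $q$.
\end{enumerate}
\end{prop}
\begin{proof}
A symbol of degree $D$ has $2D$ zeros. By~\eqref{orders}, it has at least $D/2$ of them at each cone point, and at least $2D/3$ at each cone point of order greater than $2$. This gives (i) and (ii). It also shows that a symbol of degree $3$ has a double zero at each cone point and no other zeros, which gives (iv).

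For (iii), there are two cone points $q',q''$ different from $q$, so $\ord_q[F]\le D$. In case of equality the divisor of $[F]$ is $\frac D2(2q+q'+q'')$, the points $q',q''$ have order $2$, and $q$ is the third cone point. Then $2q+q'+q''$ is the divisor of a symbol of degree $2$, by Proposition~\ref{p6}.
\end{proof}

\subsection{The Case \texorpdfstring{$s_0=0$}{s0=0}}\label{sec25}

Here $\delta$ is the usual degree, so it does not depend on the coordinates. If there are at most two cone points, then $A$ contains a polynomial of degree one by Proposition~\ref{p6}. Its real or imaginary part contradicts~\eqref{nolinear}. So there are three cone points.

Case~\ref{cb} is impossible, since by Proposition~\ref{p7}(i) a non-trivial combination of $P_1,P_2$ would vanish. In case~\ref{ca}, two cone points have order $2$, by Proposition~\ref{p7}(ii). The same holds in case~\ref{cc}, since otherwise a non-trivial combination of $P_1,P_2$ would be constant.

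The involution $\sigma$ acts on $\Gamma$ and takes the divisor of $[F]$ to that of $[\sigma F]$. By~\eqref{orders}, it permutes the cone points and preserves their orders. So it fixes a cone point $q$ such that the other two, $q'$ and $q''$, have order $2$. By Proposition~\ref{p6}, some $Q\in A$ of degree $2$ has a symbol with divisor $2q+q'+q''$. This divisor is $\sigma$-invariant, so we may take $Q$ real, and then even.

Choose coordinates with $\rho(p)=q$. By~\eqref{theta}, the highest weight of $Q^{(0)}$ is zero, so $Q\in\C[u,L]$. Proposition~\ref{p3} now contradicts~\eqref{nolinear}.

\subsection{The Case \texorpdfstring{$s_0>0$}{s0>0}}\label{sec26}

Here we are in case~\ref{cb} or~\ref{cc}.

\begin{prop}\label{p8}
If $s_0>0$, then there are three cone points.
\end{prop}
\begin{proof}
Suppose that there are at most two. By Proposition~\ref{p6}, there is a non-constant real polynomial with $\delta\le1$. Since $s_0>0$, it equals $c_0+c_1L$ plus terms of negative weight. Its variance is $c_1^2/3$, so $c_1$ is real and non-zero. Taking the odd part and rescaling, we obtain a real odd polynomial
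$$
\Lambda=L+(\text{terms of negative weight}),\qquad\delta(\Lambda)=1 .
$$
By~\eqref{bracket}, the operator $\ad\Lambda=\{\Lambda,\cdot\}$ preserves the finite-dimensional spaces $\{F\in A:\delta(F)\le D\}$. By Stokes' theorem it is self-adjoint for the inner product $\tau(F\,\sigma G)$, so it is diagonalisable. By~\eqref{bracket} again, the eigenvalue of an eigenfunction is its highest weight. Also, $\sigma$ reverses the signs of the eigenvalues.

By Proposition~\ref{p2}, one of $P_1,P_2$, call it $P$, has highest weight $a\ge1$. The largest eigenvalue occurring in $P$ is $a$. Since $P$ is real,
\begin{equation}\label{minpoly}
\prod_{k=-a}^{a}(\ad\Lambda-k)\,P=0 .
\end{equation}

By~\eqref{nolinear}, $\deg\Lambda\ge3$. Let $s>0$ be the least number with $\deg_s\Lambda=1$. Then $\Lambda^{(s)}$ consists of $L$ and at least one term of negative weight. A term of weight $-k<0$ has the odd degree $1+sk$, so $sk$ is an even integer. Let $\gamma$ be the greatest common divisor of these $k$, and let $k_*$ be the largest of them. Then $s\gamma$ is a positive even integer, so $s\gamma\ge2$.

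Put $D=\deg_sP\ge a(1+s)$. Let $-l$ be the lowest weight of $P^{(s)}$, and let $\Phi$ be the part of $P^{(s)}$ with weights congruent to $-l$ modulo $\gamma$. The operator $\ad\Lambda^{(s)}$ preserves weights modulo $\gamma$. So the top part of~\eqref{minpoly} shows that $\prod_k(\ad\Lambda^{(s)}-k)$ annihilates $\Phi$. The factors with $k\not\equiv-l\pmod\gamma$ are injective on this class of weights, because they multiply the term of highest weight by a non-zero number. Hence $\Phi$ is annihilated by a product of $J\le2a/\gamma+1$ factors.

By~\eqref{bracket}, the term of weight $-l-Jk_*$ in the result is a non-zero multiple of
$$
\prod_{j=0}^{J-1}(Dk_*-l-jk_*).
$$
So $l=(D-j)k_*$ for some $j\le2a/\gamma$. Now $(D-j)\gamma\ge a(1+s)\gamma-2a\ge a\gamma$, and therefore $l\ge a\gamma$. The term of $P^{(s)}$ of weight $-l$ has degree $D+sl$. Thus
$$
4\ge\deg P\ge D+2a\ge a(3+s).
$$
This forces $a=1$ and $\deg P=4$. But then $P$ is even, so its terms of weight $1$ are divisible by $Lv$. This gives $D\ge2+s$ and $D+2a>4$, a contradiction.
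\end{proof}

We may now use Proposition~\ref{p7}. Let $F\in A$ be non-constant. By~\eqref{theta}, the highest weight of $F^{(s_0)}$ is non-negative, and its lowest weight $-l(F)$ is non-positive. The term of lowest weight shows that
\begin{equation}\label{degbound}
\deg F\ge\delta(F)+s_0\,l(F).
\end{equation}
Moreover, $l(F)=0$ is possible only if $\delta(F)$ is even. Let $W$ be the complex span of $P_1,P_2$. Its non-zero elements are non-constant.

\medskip
{\it Case}~\ref{cb}. By~\eqref{degbound}, every non-zero $F\in W$ has $\delta(F)=2$. The only odd monomial of positive weight with $\deg_{s_0}\le2$ is $v$. So some non-zero $F\in W$ has no positive weights. The highest weight of $F^{(s_0)}$ is then zero, so $F$ contains the monomial $L^2$. This is impossible, since $F$ is odd.

\medskip
{\it Case}~\ref{cc}. Let $A_j$ be the space of even elements of $A$ with $\delta\le j$. An even monomial of positive weight has $\deg_{s_0}\ge2+s_0$, so $A_2\subset\C[u,L]$. A non-constant real element of $A_2$ has weight-zero part $c_0+cL^2$ and variance $4c^2/45$, so $c$ is real and non-zero. Since $A_2$ is $\sigma$-invariant, it follows that $\dim A_2\le2$. Also, $\dim A_3/A_2\le1$ by Proposition~\ref{p7}(i).

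By~\eqref{degbound}, $W\subset A_4$. Suppose $F\in W$ has $\delta(F)=4$. Then $l(F)=0$, and by Proposition~\ref{p7}(iii) we have $F^{(s_0)}=(Q^{(s_0)})^2$ for some $Q\in A$ with $\delta(Q)=2$ and $l(Q)=0$. The form $Q^{(s_0)}$ has an even square and contains $L^2$, so it is even. Thus $Q$ can be chosen in $A_2$. If $W$ has no such element, then $W\subset A_3$, so $W\cap A_2\neq0$.

In both cases $A_2=\langle1,Q\rangle$ with $Q$ real and non-constant, and $W\subset\C Q^2+A_3$. By Proposition~\ref{p2}, $W$ is not contained in $\C[u,L]$. So $A_3$ contains an element with a positive weight, which gives $s_0\le1$. Counting dimensions, $W$ meets $\langle1,Q,Q^2\rangle$ non-trivially, so $\deg Q\le4$.

By Proposition~\ref{p3} we may assume that $Q=L^2(1+c_1u^2+c_2uL)$. Since $\deg_{s_0}(uL^3)=4-s_0>2$, we have $c_2=0$, and then $c_1\neq0$ by~\eqref{nolinear}. From $\deg_{s_0}(u^2L^2)=4-2s_0\le2$ we obtain $s_0=1$ and $l(Q)=2$. By the previous paragraphs, $W$ then has no element with $\delta=4$. As $W\not\subset A_2$, it contains an element $R$ with $\delta(R)=3$. Proposition~\ref{p7}(iv) and~\eqref{theta} give $l(R)\ge l(Q)=2$. So $\deg R\ge5$ by~\eqref{degbound}, a contradiction.

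\medskip
Thus~\eqref{nolinear} is false. The odd part of a real polynomial of degree one is a non-zero linear integral, and Theorem~\ref{t1}(i) follows.

\subsection{Metrics without Killing Fields}\label{sec27}

\begin{prop}\label{p9}
There are Zoll metrics with independent integrals of degrees $3$ and $4$ and with no non-zero Killing vector field.
\end{prop}
\begin{proof}
Fix $\mu>1$. For small real $\varepsilon$ put
$$
m_1=\varepsilon\mu,\qquad m_2=\frac{\varepsilon}{\mu},\qquad
\kappa=\frac{\mu+\mu^{-1}+\varepsilon}{2},\qquad \nu=\kappa^2-1-m_1-m_2 ,
$$
so that $0<\nu<\kappa^2$. Define polynomials on $X$ by
\begin{equation}\label{PQ}
\begin{gathered}
U=u(1-m_1L^2),\qquad V=v(1-m_2L^2),\\
P=\frac{U+V}{2},\qquad w=\frac{V-U}{2}+\varepsilon L^3-\kappa L,\qquad Q=Lw .
\end{gathered}
\end{equation}
The equation of $X$ gives
$$
UV=1-(1+m_1+m_2)L^2+2\varepsilon\kappa L^4-\varepsilon^2L^6 .
$$
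Since $P^2=UV+(w-\varepsilon L^3+\kappa L)^2$, this is equivalent to
\begin{equation}\label{surface}
P^2=1+w^2+2\kappa Q+(\nu-2\varepsilon Q)L^2 .
\end{equation}
Where $m_1L^2\neq1$ and $m_2L^2\neq1$, the functions $(P,w,L)$ identify $X$ with the surface~\eqref{surface}. We also have $P\,\Omega=dL\wedge dw$.

For $w$ in a fixed large disc and $\varepsilon$ small, let $\varrho=\varrho(|w|^2)$ be the real solution near $\sqrt\nu$ of $\varrho^2=\nu+2\varepsilon|w|^2/\varrho$. It depends analytically on $|w|^2$ and $\varepsilon$. Define $N$ by
\begin{equation}\label{sphere}
P\in\R,\qquad L=-\frac{\bar w}{\varrho},\qquad
P^2+\frac{2\kappa|w|^2}{\varrho}-w^2-\bar w^2=1 .
\end{equation}
On $N$ we have $Q=-|w|^2/\varrho$ and $\varrho^2=\nu-2\varepsilon Q$. So~\eqref{surface} holds, and $N\subset X$.

For $\varepsilon=0$, the functions $P,w,L$ are linear coordinates on $\C^3$. The first two conditions in~\eqref{sphere} then define a real $3$-space. On it the form $uv+L^2$ equals the left side of the third condition, which is positive definite because $\kappa>\sqrt\nu$. So in this case an element of $SO(3,\C)$ takes $N$ to $N_0$. For small $\varepsilon$, the same element takes $N$ to an $\iota$-invariant sphere that is $C^\infty$-close to $N_0$.

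On $N$ the form $dL\wedge dw$ is a real multiple of $d\bar w\wedge dw$, so $\Omega|_N$ is purely imaginary. By~\ref{T3}, $N$ comes from a Zoll metric. The odd cubic $P$ and the even quartic $Q$ are real on $N$, so they give integrals of degrees $3$ and $4$ by Proposition~\ref{p1}. These are independent, since $Q$ is a non-constant function of $|w|$, while $P$ depends on $\arg w$.

Now let $\varepsilon\neq0$, and suppose that the linear form
$$
F=\alpha_1u+\alpha_2v+\alpha_3L=\frac{\alpha_1U}{1-m_1L^2}+\frac{\alpha_2V}{1-m_2L^2}+\alpha_3L
$$
is real on $N$. Write it as a rational function $f(P,w,L)$, and let $\bar f$ have the conjugate coefficients. On $N$ we have $\bar w=-\varrho L$ and $\bar L=-w/\varrho$, so
$$
f(P,w,L)=\bar f(P,-\varrho L,-w/\varrho),\qquad \varrho=\sqrt{\nu-2\varepsilon Q}.
$$
Since $N$ is totally real, this is an identity in the field $\C(X)(\varrho)$. The polynomial $\nu-2\varepsilon Q$ has highest weight $1$, so it is not a square in $\C(X)$. Hence the identity remains true with $-\varrho$ in place of $\varrho$. Restricting to $N$ and conjugating, we find $f(P,-w,-L)=f(P,w,L)$.

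This substitution exchanges $U$ and $V$ and reverses the sign of $L$. Comparing weights gives $\alpha_3=0$ and $\alpha_1(1-m_2L^2)=\alpha_2(1-m_1L^2)$. As $m_1\neq m_2$, we obtain $F=0$. So there is no non-zero linear integral.
\end{proof}

\begin{prop}\label{p10}
There are Zoll metrics with independent integrals of degrees $3$ and $5$ and with no non-zero Killing vector field.
\end{prop}
\begin{proof}
We use one of the classical triangular automorphisms of $X$, see~\cite{ML}. For small real $\varepsilon\neq0$ put
$$
L'=L+\varepsilon u^3,\qquad v'=v-2\varepsilon Lu^2-\varepsilon^2u^5 .
$$
The map $(u,v,L)\mapsto(u,v',L')$ preserves $X$ and $\Omega$ and commutes with $\iota$. By~\ref{T3}, the sphere $N=\{L'\in\R,\ v'=\bar u\}$ comes from a Zoll metric. The polynomials $L'$ and $u+v'$ give independent integrals of degrees $3$ and $5$. The conjugates
$$
\sigma u=v',\qquad \sigma L=L'-\varepsilon v'^3,\qquad \sigma v=\bigl(1-(\sigma L)^2\bigr)/v'
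$$
have the distinct degrees $5$, $15$, and $25$. So no non-zero linear form is real.
\end{proof}

In Proposition~\ref{p9}, the integrals $Q$ and $P^2$ have degrees $4$ and $6$. So the pairs $(3,4)$, $(3,5)$, and $(4,6)$ occur without a Killing field. Multiplying an integral by $H$ raises its degree by $2$. In this way we reach, up to order, every pair with $3\le n_1\le n_2$ except $(3,3)$ and $(4,4)$. The proof of Theorem~\ref{t1} is complete.

\section{Comparison with Known Results}\label{sec3}

The main theorem of~\cite{DMPS} treats the pair of degrees $(1,3)$, and the pair $(2,2)$ is covered by~\cite{Kiyohara91}. Theorem~\ref{t2} shows that the pairs $(2,3)$ and $(3,3)$ give no further Zoll metrics. Theorem~\ref{t1} also reduces the pairs $(4,4)$ and $(2,n)$, for every $n$, to the setting with a linear integral considered in~\cite{Novichkov,Valent}.

The proof of Theorem~\ref{t1} does not use the results of~\cite{DMPS}. The decomposition into eigenfunctions in Proposition~\ref{p8} follows the idea of~\cite{MS,DMPS}. The difference is that $\Lambda$ is not known in advance to be a linear integral.

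\subsection{Relation of the Cubic--Quartic Metrics to Valent's Family}

The polynomials $U,V$ in~\eqref{PQ} also describe rotationally symmetric metrics. For small real $m_1,m_2$, the sphere $\{L\in[-1,1],\ V=\overline U\}$ satisfies the hypotheses of~\ref{T3}. Its metric has the linear integral $L$ and the complex conjugate cubic integrals $U,V$, with
$$
UV=(1-L^2)(1-m_1L^2)(1-m_2L^2).
$$
On the level $2H=1$, this is the relation between the integrals of Valent's cubic family~\cite{Valent}, as recorded in~\cite[Section~3.1]{DMPS}.

On the sphere~\eqref{sphere}, the same polynomial $P$ is real, but $Q$ takes the place of $L$. From~\eqref{surface} one finds $\{P,Q\}=(\nu-2\varepsilon Q)L^2-w^2$, and hence
$$
\{P,Q\}^2=(P^2-1-2\kappa Q)^2-4Q^2(\nu-2\varepsilon Q).
$$
Thus the relation between the new integrals is a deformation of the simple singularity $E_6$, whereas the rotationally symmetric relation is of type $A$.

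The metrics of Proposition~\ref{p9} are obtained for small $\varepsilon$, and they are specified by the explicit spheres~\eqref{sphere} rather than by a formula for $g$. We do not claim that they exhaust the Zoll metrics with a cubic and a quartic integral and no Killing field.

\end{document}
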